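\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fC}{\mathbf C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bas}{\operatorname{Bas}}
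\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Almost every partially hyperbolic system]{Physical measures and Dolgopyat estimates for almost every partially hyperbolic system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every smooth partially hyperbolic system, in the sense of prevalence, has finitely many physical measures, that their basins cover Lebesgue almost every point, and that each is exponentially mixing up to a finite period. We only assume a strong unstable cone field on a trapping region. The dimension and the behaviour of the central direction are arbitrary, no invariant volume is required, and the map may be invertible or have critical points. This proves the finiteness part of Palis' conjecture for these systems in the $\cC^\infty$ topology. Moreover, every unstable disc equidistributes exponentially fast, so that every Gibbs $u$-state is a combination of physical measures. The underlying estimate also gives a Dolgopyat inequality, Edgeworth expansions of all orders and exponential mixing of circle extensions.
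\end{abstract}
\maketitle

\section{Introduction}
A basic question in smooth ergodic theory is whether a typical system has a finite statistical description. Palis conjectured that, for a dense set of systems, finitely many physical measures describe the orbit of Lebesgue almost every point \cite{Pa}. Partially hyperbolic attractors are the main test case. They always carry Gibbs $u$-states \cite{PS}, but whether these are physical, finite in number or mixing depends on the central direction. There is a good theory when the centre is mostly contracting or mostly expanding \cite{BV,ABV,Do00}. A neutral centre requires cancellations of the kind found by Dolgopyat \cite{Do98,Do02}.

Tsujii proved finiteness for generic partially hyperbolic endomorphisms of surfaces \cite{Ts05}. Quasi-compactness of the transfer operator was obtained under transversality and pinching conditions in \cite{CL}, and for virtually expanding maps in \cite{Ts23}. For a class of such maps of $\bT^2$, Castorrini and Fernando \cite{CF} proved a Dolgopyat inequality under a further transversality condition, and deduced Edgeworth expansions and exponential mixing of circle extensions. Other results concern fast-slow maps \cite{DL,DFF}, perturbations of time-one maps of three-dimensional Anosov flows \cite{TZ}, and diffeomorphisms that expand on average and have an exponent gap \cite{COSY}. Gibbs $u$-states have been studied by measure rigidity methods in \cite{Ka,ALMS,BEFR}. The finiteness and mixing results just quoted all restrict the dimension or the behaviour of the centre.

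Our main technical result, Theorem~\ref{thm:main}, removes these restrictions for almost every system. It provides a Banach space on which the transfer operator is quasi-compact, together with a Dolgopyat inequality. We give two applications. Theorem~\ref{thmA} establishes finiteness of physical measures, exponential mixing and the classification of Gibbs $u$-states. Theorem~\ref{thmB} gives limit theorems and exponential mixing of circle extensions. The price for this generality is that the hypothesis is a probabilistic one. We obtain a prevalent, hence dense, set of systems. We do not show that it is open, and we give no criterion that can be checked for an individual map.

The proof never looks at the central direction. We subtract from the transfer operator a smoothed copy of it, and show that the powers of the difference decay exponentially. For a randomly perturbed map, a high moment of such a power is an integral over several orbits. If these orbits visit a small ball only once, averaging over the perturbation in that ball produces a cancellation. If they revisit almost every ball, they have exponentially small measure, by the expansion along the unstable cone. This works for times that are polynomial in the logarithm of the smoothing scale, and an induction on scales extends the bound to all times.

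Perturbing an orbit at points that it does not revisit is an idea from the genericity arguments of Tsujii \cite{Ts05} and Kaloshin--Hunt \cite{KH}. The moment computation is modelled on the trace method for random matrices \cite{FK}, and the induction is in the spirit of multiscale analysis \cite{FS}. The passage from quasi-compactness to invariant measures follows the usual pattern, as in \cite{GL,CF}.

Section~\ref{sec:setting} contains the assumptions and the statements. Section~\ref{sec:transfer} constructs the Banach spaces and reduces Theorem~\ref{thm:main} to one estimate, which is proved in Section~\ref{sec:key}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:A} and~\ref{sec:B}. Appendix~\ref{app} contains the distortion estimates.

\section{Setting and main results}\label{sec:setting}

\subsection{Assumptions on the map}
Let $M$ be a closed smooth manifold and $U\subset M$ a nonempty open set, possibly equal to $M$. Fix a Riemannian metric with volume $\vol$, a number $\lambda>1$ and an integer $n_0\ge1$. Fix also a continuous field $Q_x$, $x\in\overline U$, of nondegenerate quadratic forms with $k\ge1$ positive squares, and set $\fC_x=\{v\in T_xM:Q_x(v)\ge0\}$. A map $F\in\cC^\infty(M,M)$ is \emph{partially hyperbolic on $U$} if $F(\overline U)\subset U$ and the following hold for all $x\in\overline U$.

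\medskip
\textbf{(A1)} $D_xF(\fC_x\setminus\{0\})\subset\operatorname{int}\fC_{F(x)}$.

\smallskip
\textbf{(A2)} $\|D_xFv\|>\lambda\|v\|$ for all $v\in\fC_x\setminus\{0\}$.

\smallskip
\textbf{(A3)} For every $k$-plane $V\subset\fC_x$, the map $T_xM/V\to T_{F^{n_0}(x)}M/D_xF^{n_0}V$ induced by $D_xF^{n_0}$ has norm smaller than $\min\{\|D_xF^{n_0}v\|:v\in V,\ \|v\|=1\}$.

\medskip
These conditions are $\cC^1$-open. By separability, countably many choices of the metric, $\lambda$, $n_0$ and $Q$ account for all partially hyperbolic maps on $U$, so nothing is lost by fixing them.

\begin{ex}
Let a diffeomorphism have an attractor with a dominated splitting $E^{cs}\oplus E^{uu}$, where $E^{uu}$ is uniformly expanding. In an adapted metric \cite{Gou}, it satisfies \textbf{(A1)}--\textbf{(A3)} on a trapping neighbourhood. No condition is imposed on $E^{cs}$. The maps of \cite{CL,CF} are also included, after replacing the metric by $\sum_{i<n}\lambda^{-2i}\|DF^iv\|^2$ with $\lambda$ slightly below their expansion rate and $n$ large. Critical points are allowed.
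\end{ex}

Let $\bD_a$ be the open ball of radius $a$ centred at $0\in\bR^k$. An \emph{unstable disc} is a smooth immersion $\psi:\overline{\bD}_2\to U$ whose tangent spaces lie in the cones. Then $F\circ\psi$ is an unstable disc too. A \emph{standard measure} is a measure $\psi_*(\varrho\,\dd t)$ with $\psi$ an unstable disc and $\varrho\in\cC_c^\infty(\bD_1)$. A \emph{smooth density} is a measure $v\vol$ with $v\in\cC_c^\infty(U)$, and we identify it with $v$.

The basin $\Bas(\mu)$ of an invariant probability $\mu$ is the set of $x\in U$ such that $\frac1n\sum_{i<n}\delta_{F^i(x)}\to\mu$ weakly. We call $\mu$ \emph{physical} if $\vol(\Bas(\mu))>0$.

\subsection{Almost every map and observable}
We perturb the map together with an observable $\tau\in\cC^\infty(M,\bR)$. Embed $M$ in $(-1,1)^D\subset\bR^D$, and let $\fp$ be the projection of a tubular neighbourhood onto $M$. If $G=(g,\tau)\in\cC^\infty(M,\bR^D\times\bR)$ and $g$ takes values in this neighbourhood, we say that $G$ \emph{represents} the pair $(F,\tau)=(\fp\circ g,\tau)$. For $z\in\bR^{D+1}$ we write $\fp(z)$ for the projection of its first $D$ coordinates.

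Fix a smooth probability density $\chi$ on $\bR$ such that $\gamma(\zeta)=\prod_{l=1}^{D+1}\chi(\zeta_l)$ is supported in the unit ball, and put $\gamma_s(\zeta)=s^{-D-1}\gamma(\zeta/s)$. Let $b\in\cC^\infty(\bR^D)$ be equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Set
\[
a_j=2^{-j/2},\qquad \delta_j=2^{-\sqrt j},
\]
and let $\cN_j$ be a maximal $\delta_j$-separated subset of $M\subset\bR^D$. Given any $j_*\ge1$, define
\begin{equation}\label{eq:X}
X(x)=\sum_{j\ge j_*}\ \sum_{c\in\cN_j}\omega_{j,c}\,b\Big(\frac{x-c}{\delta_j}\Big),
\end{equation}
where the $\omega_{j,c}\in\bR^{D+1}$ are independent and $\omega_{j,c}$ has density $\gamma_{a_j}$. The $j$-th term has $\cC^l$ norm at most $C_l2^{-j/2+l\sqrt j}$. Thus the law $\bP$ of $X$ has compact support in $\cC^\infty(M,\bR^{D+1})$, and this support shrinks to $0$ as $j_*\to\infty$.

\begin{defn}
A property holds for \emph{almost every} $(F,\tau)$ if, for every $G_0\in\cC^\infty(M,\bR^{D+1})$, it holds for $\bP$-almost every $X$ such that $G_0+X$ represents a pair with $F$ partially hyperbolic on $U$.
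\end{defn}

This is prevalence in the sense of \cite{HSY,KH}. Our results hold for every $j_*$, so they hold on a $\cC^\infty$-dense set. Also, given any smooth finite-dimensional family $G_t$, Fubini's theorem shows that for $\bP$-almost every $X$ they hold for Lebesgue almost every partially hyperbolic member of the family $G_t+X$.

\subsection{Main results}
Put $r=D+2$, and fix a submultiplicative norm on $\cC^r(M)$ that dominates the supremum norm and has $\|1\|_{\cC^r}=1$. The dual norm is denoted by $\|\cdot\|_w$. On elements of $(\cC^r)'$ supported in $\overline U$ we define the twisted transfer operators by
\[
\langle\cL_\nu u,\varphi\rangle=\langle u,e^{i\nu\tau}\varphi\circ F\rangle,\qquad\nu\in\bR .
\]
We write $\cL=\cL_0$ and $\tau_n=\sum_{i<n}\tau\circ F^i$.

\begin{thm}[Quasi-compactness and Dolgopyat inequality]\label{thm:main}
Let $\theta\in(\lambda^{-k/2},1)$. The following hold for almost every $(F,\tau)$.
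\begin{enumerate}[label=(\alph*),leftmargin=*]
\item There is a Banach space $\cB$, continuously embedded in $(\cC^r)'$, that contains all smooth densities and standard measures, and satisfies $\|\varphi u\|_\cB\le C\|\varphi\|_{\cC^r}\|u\|_\cB$. The operator $\cL$ is power bounded on $\cB$, with essential spectral radius at most $\theta$.
\item There are $\nu_0,A>0$ such that, if $u$ is a smooth density, a standard measure or a physical measure, then for all $n\ge0$ and $|\nu|\ge\nu_0$
\begin{equation}\label{eq:DI}
\Big|\int\varphi\,e^{i\nu\tau_n}\,\varphi'\circ F^n\,\dd u\Big|\le C_u|\nu|^A\theta^n\|\varphi\|_{\cC^r}\|\varphi'\|_{\cC^r}.
\end{equation}
\end{enumerate}
\end{thm}

The number $\lambda^{-k/2}$ is the square-root bound familiar from extensions of expanding maps \cite{Ts08,Fa}.

\begin{bigthm}[Physical measures]\label{thmA}
The following hold for almost every $F$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
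\item There are finitely many physical measures $\mu_1,\dots,\mu_\ell$, and they are ergodic. Their basins cover Lebesgue almost every point of $U$, and Lebesgue almost every point of every unstable disc.
\item There are $q\ge1$ and $F^q$-invariant probabilities $\eta_1,\dots,\eta_{\ell'}$, permuted by $F$, whose averages over the cycles of this permutation are the $\mu_i$. Each $(F^q,\eta_l)$ is exponentially mixing for H\"older observables.
\item There is $\vartheta<1$ such that, for every standard measure or smooth density $\sigma$,
\[
\Big|\int\varphi\circ F^{qn}\,\dd\sigma-\sum_l\sigma(\Bas(\eta_l))\,\eta_l(\varphi)\Big|\le C_\sigma\vartheta^n\|\varphi\|_{\cC^r}.
\]
Here the basins are taken with respect to $F^q$.
\item If $F$ is a diffeomorphism, every Gibbs $u$-state in $U$ is a convex combination of $\mu_1,\dots,\mu_\ell$.
\end{enumerate}
\end{bigthm}

\begin{bigthm}[Limit theorems and circle extensions]\label{thmB}
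For almost every $(F,\tau)$ and every mixing physical measure $\mu$ of $F$, the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every real $\varphi\in\cC^r$ satisfies the central limit theorem, possibly with zero variance.
\item The asymptotic variance $\varsigma^2$ of $\tau$ is positive. Let $\Phi$ be the distribution function of the centred Gaussian law with this variance. There are polynomials $P_1,P_2,\dots$ such that, for every $J\ge1$ and uniformly in $z\in\bR$,
\[
\mu\Big(\frac{\tau_n-n\mu(\tau)}{\sqrt n}\le z\Big)=\Phi(z)+\sum_{i=1}^Jn^{-i/2}P_i(z)\Phi'(z)+o(n^{-J/2}).
\]
\item The map $\tilde F(x,z)=(F(x),z+\tau(x))$ of $M\times\bT$ is exponentially mixing for H\"older observables with respect to $\mu\times\operatorname{Leb}$.
\end{enumerate}
\end{bigthm}

\begin{oss}
The period $q$ cannot be removed, since an attractor may robustly consist of several pieces that are cyclically permuted. For a diffeomorphism, every nonempty compact invariant subset of $U$ that is saturated by strong unstable leaves carries a Gibbs $u$-state \cite{PS}. Theorem~\ref{thmA}(d) therefore bounds by $\ell$ the number of pairwise disjoint such sets, and in particular the number of quasi-attractors in $U$.
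\end{oss}

\section{Transfer operators}\label{sec:transfer}

Fix $G_0$ and $\theta$, and write $G=G_0+X$. The set of $\omega=(\omega_{j,c})$ for which $G$ represents a partially hyperbolic map is open in a compact product space. It is thus a countable union of compact cylinders, each defined by restricting finitely many coordinates. We work in one such cylinder, of positive probability, with the conditional probability.

By compactness there is $\zeta_0>0$ such that the maps
\[
F_\zeta=\fp(G+\zeta),\qquad \zeta\in\bR^{D+1},\ |\zeta|\le\zeta_0,
\]
send $\overline U$ into a fixed compact set $U_0\subset U$ and satisfy \textbf{(A1)}, \textbf{(A2)}, and such that any composition of $n_0$ of them satisfies \textbf{(A3)}. Choose $j_1\ge\max\{j_*,2\}$ such that, for $j\ge j_1$, we have $4a_j\le\zeta_0$ and the cylinder does not restrict the $\omega_{j,c}$.

Put $\kappa=(\theta\lambda^{k/2})^{1/6}>1$ and $\theta_i=\kappa^i\lambda^{-k/2}$, so that $\theta_6=\theta$. Let $e_\xi(x)=e^{i\xi\cdot x}$ for $\xi\in\bZ^D$, and $\langle\xi\rangle=1+|\xi|$. Extending functions from $M$ to $(-\pi,\pi)^D$, we can write every $\varphi\in\cC^r$ as
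\begin{equation}\label{eq:fourier}
\varphi=\sum_\xi c_\xi e_\xi,\qquad\sum_\xi\langle\xi\rangle|c_\xi|\le C_*\|\varphi\|_{\cC^r}.
\end{equation}
Fix an integer $m\ge1$ with $3C_*\le\kappa^m$. Constants denoted by $C$ never depend on $j$, $n$ or $\nu$.

\subsection{The norms}
For $j\ge j_1$ define a smoothed version of $\cL_\nu$ by
\[
\langle\cK_{j,\nu}u,\varphi\rangle=\int\gamma_{2^{-j}}(\zeta)\,\langle u,e^{i\nu(\tau+\zeta_{D+1})}\varphi\circ F_\zeta\rangle\,\dd\zeta,
\]
and set
\[
T_\nu=\cL_\nu^m,\qquad R_{j,\nu}=\cK_{j,\nu}\cL_\nu^{m-1},\qquad S_{j,\nu}=T_\nu-R_{j,\nu}.
\]
Up to the factor $\hat\chi(2^{-j}\nu)=\int e^{i2^{-j}\nu s}\chi(s)\,\dd s$, the distribution $\cK_{j,\nu}u$ is obtained by mollifying $g_*(e^{i\nu\tau}u)$ in $\bR^D$ at scale $2^{-j}$ and pushing it forward by the submersion $\fp$. Hence $R_{j,\nu}u$ is a smooth density supported in $U_0$, and for every $K$
\begin{equation}\label{eq:R}
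\|R_{j,\nu}u\|_{\cC^{K+1}}\le C_K^j\,|\hat\chi(2^{-j}\nu)|\,\|u\|_w\qquad(|\nu|\le4^j).
\end{equation}

\begin{defn}
A \emph{$(j,\nu)$-word} of length $|W|=n\ge0$ is an operator
\[
W=S_{j,\nu_n}\varphi_n\cdots S_{j,\nu_1}\varphi_1,
\]
where $\nu_i\in\{0,\nu\}$ and $\varphi_i$ denotes multiplication by a function with $\|\varphi_i\|_{\cC^r}\le1$. We set
\[
\|u\|_{j,\nu}=\sup_W\theta_5^{-m|W|}\|Wu\|_w .
\]
We denote by $\cB_{j,\nu}$ the space of $u\in(\cC^r)'$, supported in $\overline U$, for which this is finite.
\end{defn}

This norm dominates $\|\cdot\|_w$ and is lower semicontinuous for weak-$*$ convergence, so $\cB_{j,\nu}$ is a Banach space. By construction,
\begin{equation}\label{eq:S}
\|\varphi u\|_{j,\nu}\le\|\varphi\|_{\cC^r}\|u\|_{j,\nu},\qquad\|S_{j,\nu'}u\|_{j,\nu}\le\theta_5^m\|u\|_{j,\nu}\quad(\nu'\in\{0,\nu\}).
\end{equation}
The whole difficulty is to show that the space is not trivial. This is done in Section~\ref{sec:key}, where we prove the following.

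\begin{prop}[Main estimate]\label{prop:key}
There is an integer $K$ such that, almost surely, there are $j_0$ and $C$ with the following property. For $j\ge j_0$ and $|\nu|\le4^j$,
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\|v\|_{j,\nu}\le C^j\|v\|_{\cC^K}$ for every smooth density $v$ supported in $U_0$;
\item $\|u\|_{j,\nu}\le C_uC^j$ for every smooth density or standard measure $u$.
\end{enumerate}
\end{prop}

Outside Section~\ref{sec:key} we fix an $\omega$ for which this holds.

\subsection{Quasi-compactness}
Let $j\ge j_0$, $|\nu|\le4^j$ and $\nu'\in\{0,\nu\}$. Abbreviate $T=T_{\nu'}$, $S=S_{j,\nu'}$ and $R=R_{j,\nu'}$.

\begin{lem}\label{lem:qc}
On $\cB_{j,\nu}$ the operator $R$ is compact, and $T$ is power bounded with essential spectral radius at most $\theta_5^m$. For smooth densities $v$ supported in $U_0$,
\begin{equation}\label{eq:Tv}
\sup_n\|T^nv\|_{j,\nu}\le C^j\|v\|_{\cC^K}.
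\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:R} and Proposition~\ref{prop:key}(i), $R$ is compact and $\|Ru\|_{j,\nu}\le C^j\|u\|_w$. Since $T=S+R$, the bound on the essential spectral radius follows from \eqref{eq:S}. Next,
\begin{equation}\label{eq:renewal}
T^n=S^n+\sum_{i<n}S^iRT^{n-1-i}=S^n+\sum_{i<n}T^{n-1-i}RS^i .
\end{equation}
As $T$ does not increase the total variation of a measure, the first identity gives \eqref{eq:Tv}. For $u\in\cB_{j,\nu}$, the smooth density $RS^iu$ has $\cC^K$ norm at most $C^j\theta_5^{mi}\|u\|_{j,\nu}$. The second identity and \eqref{eq:Tv} now give power boundedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\cB_0=\cB_{j_0,0}$ and $\cB=\sum_{l<m}\cL^l\cB_0$, with
\[
\|u\|_\cB=\inf\Big\{\sum_{l<m}\|u_l\|_{j_0,0}:u=\sum_{l<m}\cL^lu_l\Big\}.
\]
This is a quotient of $\cB_0^m$ by a closed subspace, and $\cL$ is bounded on it. Multiplications are bounded because $\varphi\cL^lu_l=\cL^l(\varphi\circ F^l\cdot u_l)$. The operator $\cL^{mn}$ is induced by $T_0^n$ acting on each $u_l$, and $T_0^n-S_{j_0,0}^n$ is compact. So $\cL$ is power bounded, and $\cL^{mn}$ maps the unit ball into finitely many balls of radius $2\theta_5^{mn}$. By Nussbaum's formula \cite{Nu}, the essential spectral radius is at most $\theta_5$.
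\end{proof}

\subsection{Ergodic properties}
By Lemma~\ref{lem:qc}, on $\cB_0$ we have $T_0^n=\sum_zz^n\Pi_z+O(\vartheta^n)$ for some $\vartheta<1$. The sum is over finitely many eigenvalues of modulus one, and the projections $\Pi_z$ have finite rank. We put $\Pi_z=0$ for the other $z$ of modulus one. Fix a smooth density $v_*\ge0$ with $v_*\ge1$ on $U_0$, and let
\[
\bar\mu=\Pi_1v_*=\lim_{n\to\infty}\frac1n\sum_{i<n}T_0^iv_* .
\]
This is a nonzero, positive, $F^m$-invariant measure.

\begin{lem}\label{lem:eigen}
If $u\in\cB_{j,\nu}$ and $T_{\nu'}u=zu$ with $|z|=1$, then $u=\phi\bar\mu$ with $\phi\in L^\infty(\bar\mu)$, and $e^{i\nu'\tau_m}\phi=z\,\phi\circ F^m$ holds $\bar\mu$-almost everywhere.
\end{lem}

\begin{proof}
We have $|RS^iu|\le C_u\theta_5^{mi}v_*$. By the second identity in \eqref{eq:renewal},
\[
|\langle z^nu-S^nu,\varphi\rangle|\le C_u\sum_{i<n}\theta_5^{mi}\int|\varphi|\,\dd(T_0^{n-1-i}v_*).
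\]
Averaging over $n$ gives $|\langle u,\varphi\rangle|\le C_u'\bar\mu(|\varphi|)$, so $u=\phi\bar\mu$ with $\phi$ bounded. Testing the eigenvalue equation against $\bar\phi$ yields $\int e^{i\nu'\tau_m}\phi\,\bar\phi\circ F^m\,\dd\bar\mu=z\int|\phi|^2\dd\bar\mu$. This is the equality case of the Cauchy--Schwarz inequality, and the identity follows.
\end{proof}

\begin{prop}\label{prop:erg}
There are a multiple $q$ of $m$, a number $\vartheta<1$ and a projection $\Pi$ such that $\|\cL^{qn}-\Pi\|_{\cB_0}\le C\vartheta^n$. The measure $\bar\mu$ has finitely many ergodic components $\eta_1,\dots,\eta_{\ell'}$ for $F^q$. They span the range of $\Pi$, and $\Pi(\varphi\eta_l)=\eta_l(\varphi)\eta_l$ for $\varphi\in\cC^r$. Moreover $\|\eta_l\|_{j,\nu}\le C^j$ whenever $j\ge j_0$ and $|\nu|\le4^j$.
\end{prop}

\begin{proof}
For $|z|=1$, let $P_z$ be the orthogonal projection of $L^2(\bar\mu)$ onto $E_z=\{\phi:\phi=z\,\phi\circ F^m\}$. Von Neumann's ergodic theorem gives $\Pi_z(\varphi\bar\mu)=(P_z\varphi)\bar\mu$ for $\varphi\in\cC^r$. Since $\cC^r$ is dense in $L^2(\bar\mu)$ and $\Pi_z$ has finite rank, $\phi\mapsto\phi\bar\mu$ maps $E_z$ into the range of $\Pi_z$. By Lemma~\ref{lem:eigen} it is onto, and the elements of $E_z$ are bounded. If $\phi\in E_z$ then $\phi^l\in E_{z^l}$. Hence the finitely many peripheral eigenvalues are roots of unity.

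Choose $q$ so that they all satisfy $z^{q/m}=1$, and put $\Pi=\sum_z\Pi_z$. By von Neumann's theorem again, $\Pi(\varphi\bar\mu)=\bar\varphi\bar\mu$, where $\bar\varphi$ is the conditional expectation of $\varphi$ on the $F^q$-invariant sets. So the $F^q$-invariant functions in $L^2(\bar\mu)$ form a finite-dimensional space, which corresponds to the range of $\Pi$. This gives the assertions about the ergodic components.

Finally, apply the second identity in \eqref{eq:renewal}, with $j=j_0$ and $\nu'=0$, to $\eta_l=T_0^{qn}\eta_l$. It exhibits $\eta_l$ as a weak-$*$ limit of sums of terms $T_0^{n_i}v_i$, where the $v_i$ are supported in $U_0$ and $\sum_i\|v_i\|_{\cC^K}\le C$. The last claim follows from \eqref{eq:Tv} and lower semicontinuity.
\end{proof}

\subsection{The twisted operators}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $u$ be a smooth density, a standard measure or one of the $\eta_l$. The case of physical measures then follows from Theorem~\ref{thmA}(b), whose proof does not use \eqref{eq:DI}.

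Given a large $|\nu|$, choose $j$ with $4^{j-1}<|\nu|\le4^j$. Then $2^{-j}|\nu|\ge2^{j-2}$, and $\hat\chi$ decays faster than any power. By \eqref{eq:R} and Proposition~\ref{prop:key}(i), the norm of $R_{j,\nu}$ on $\cB_{j,\nu}$ tends to $0$ as $|\nu|\to\infty$. Hence $T_\nu$ has norm at most $\theta^m$ on $\cB_{j,\nu}$ for $|\nu|\ge\nu_0$. For $n=mn'+l$ with $0\le l<m$, the integral in \eqref{eq:DI} is
\[
\langle T_\nu^{n'}(\varphi u),e^{i\nu\tau_l}\varphi'\circ F^l\rangle .
\]
The test function has $\cC^r$ norm at most $C|\nu|^r\|\varphi'\|_{\cC^r}$, and $\|\varphi u\|_{j,\nu}\le C_uC^j\|\varphi\|_{\cC^r}$. Since $C^j$ is bounded by a power of $|\nu|$, we obtain \eqref{eq:DI}.
\end{proof}

By density of $\cC^r$ in $L^2(\bar\mu)$, it follows that
\begin{equation}\label{eq:L2}
\int\phi\,e^{i\nu\tau_{mn}}\phi'\circ F^{mn}\,\dd\bar\mu\to0\qquad(\phi,\phi'\in L^2(\bar\mu),\ |\nu|\ge\nu_0).
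\end{equation}
This makes a separate non-arithmeticity assumption unnecessary.

\begin{lem}\label{lem:mid}
For every $\nu_1>0$ there is $\vartheta<1$ such that, for all $|\nu|\ge\nu_1$, the bound \eqref{eq:DI} holds with $\vartheta$ in place of $\theta$ and with $C_u$ depending on $\nu_1$.
\end{lem}

\begin{proof}
Let $\nu\ne0$ and choose $j\ge j_0$ with $|\nu|\le4^j$. Suppose that $T_\nu$ has an eigenvalue $z$ of modulus one on $\cB_{j,\nu}$. Lemma~\ref{lem:eigen} gives a bounded $\phi\neq0$ with $e^{il\nu\tau_m}\phi^l=z^l\phi^l\circ F^m$ for all $l\ge1$. For large $l$ this contradicts \eqref{eq:L2}. So, by Lemma~\ref{lem:qc}, $T_\nu$ has spectral radius less than one. On the same space, $T_{\nu+\beta}=T_\nu e^{i\beta\tau_m}$ is norm continuous in $\beta$. The exponential bound is therefore locally uniform in $\nu$, and we conclude by compactness of $\{\nu_1\le|\nu|\le\nu_0\}$.
\end{proof}

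\section{Proof of the main estimate (Proposition~\ref{prop:key})}\label{sec:key}

\subsection*{Road map}
We first treat words whose duration $N=mn$ satisfies $j\le N\le j^3$. Lemma~\ref{lem:rec} is deterministic. It shows that, outside an exponentially small set, a tuple of orbits has many points that are $3\delta_j$-far from all the others. Lemma~\ref{lem:mom} turns these points into cancellations and bounds the moments of a matrix coefficient of a word. Lemma~\ref{lem:finite} uses the Borel--Cantelli lemma to control all words and all discs at once. In Section~\ref{sub:all} we remove the restriction $N\le j^3$.

The integer $K\ge2$ will be fixed in Lemma~\ref{lem:finite}. An unstable disc has \emph{size at most $L$} if $\|\psi\|_{\cC^K}\le L$ and $\|D\psi\,v\|\ge|v|/L$ for all $v$. Until we apply the Borel--Cantelli lemma, all constants are uniform in $\omega$. We write $\delta=\delta_j$ and $a=a_j$, and $|E|$ is the Lebesgue measure of $E$.

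\subsection{Recurrence}
Fix $\epsilon\in(0,1)$ with $\lambda^{-(1-\epsilon)k/2}<\theta_1$. Consider $p$ sequences of points $x^\alpha_i\in M$, indexed by the \emph{positions} $(\alpha,i)$, where $1\le\alpha\le p$ and $0\le i<N=mn$. A position is \emph{marked} if $i\equiv m-1\pmod m$, so there are $pn$ marked positions. A position is \emph{isolated} if its point is at Euclidean distance greater than $3\delta$ from the points of all other positions.

\begin{lem}\label{lem:rec}
Given $L$ and $p$, the following holds for all large $j$ and $j\le N\le j^3$. Let $\psi$ have size at most $L$, let $|\zeta^\alpha_i|\le2^{1-j}$, and define
\[
x^\alpha_0=\psi(t_\alpha),\qquad x^\alpha_{i+1}=F_{\zeta^\alpha_i}(x^\alpha_i).
\]
Then the set of $(t_1,\dots,t_p)\in\bD_1^p$ for which fewer than $\epsilon pn$ marked positions are isolated has measure at most $\theta_1^{pN}$.
\end{lem}

\begin{proof}
Extend the orbits by putting $\zeta^\alpha_i=0$ for $i\ge N$, and consider all positions with $i<N+m$.

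\emph{Step 1: there are many repetitions.} Suppose that fewer than $\epsilon pn$ marked positions are isolated. Two points that are $3\delta$-close stay $\delta'$-close for $m$ steps, where $\delta'=C\delta$, because $2^{1-j}\le\delta$. Hence at least $(1-\epsilon)pN$ positions are $\delta'$-close to some other position.

Order the positions lexicographically, and call a position a \emph{repeat} if it is $2\delta'$-close to an earlier one. If a position $y$ is not a repeat and is $\delta'$-close to $y'\ne y$, then $y'$ is later than $y$ and is a repeat. Two such positions $y$ cannot share the same $y'$, since the later of the two would be a repeat. So there are at least $(1-\epsilon)pN/2$ repeats.

Let $\ell_j=\lceil\log_\lambda(1/\delta)\rceil$. Choosing greedily, we find
\[
q_j=\lceil(1-\epsilon)pN/(2\ell_j)\rceil
\]
repeats such that those on the same orbit are at least $\ell_j$ steps apart. For each of them choose an earlier $2\delta'$-close position, called its partner. The number of possible patterns of repeats and partners is at most $(2pN)^{2q_j}$.

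\emph{Step 2: the measure of a pattern.} Fix a pattern, an index $\alpha$ and the points $t_1,\dots,t_{\alpha-1}$. Let $s_1<\dots<s_Q$ be the selected times on the orbit $\alpha$. Let $E$ be the set of $t=t_\alpha\in\bD_1$ for which these $Q$ positions are $2\delta'$-close to their partners. We claim that $|E|\le C(C\delta^k)^Q$.

Write $\psi_s(t)=x^\alpha_s$, and use the distances $d_s$, the balls $B_s$ and the radius $r_0$ of Lemma~\ref{lem:geom}. Let $s$ be a selected time. Then
\begin{equation}\label{eq:diam}
t,t'\in E,\quad d_s(t,t')\le r_0\quad\Longrightarrow\quad d_s(t,t')\le C\delta .
\end{equation}
Indeed, if the partner lies on an earlier orbit, its point is fixed and $\dist(\psi_s(t),\psi_s(t'))\le C\delta$. If the partner is $(\alpha,l)$ with $l<s$, then
\[
\dist(\psi_s(t),\psi_s(t'))\le C\delta+d_l(t,t')\le C\delta+\lambda^{-1}d_s(t,t').
\]
In both cases the left side is at least $\lambda^{-1/2}d_s(t,t')$, and \eqref{eq:diam} follows.

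The sets $V_s=\bigcup_{t\in E}B_s(t,r_0/2)$ contain $E$ and decrease with $s$. For a selected time $s$, take a maximal $r_0$-separated subset $E'$ of $E$ for $d_s$. The balls $B_s(t,r_0/2)$, $t\in E'$, are disjoint and contained in $V_s$. By \eqref{eq:diam} and $\lambda^{-\ell_j}\le\delta$, the balls $B_s(t,C\delta)$, $t\in E'$, cover $V_{s+\ell_j}$. Lemma~\ref{lem:geom}(c) gives $|V_{s+\ell_j}|\le C\delta^k|V_s|$. Applying this at $s_1,\dots,s_Q$ proves the claim.

\emph{Step 3: conclusion.} Integrate successively in $t_p,\dots,t_1$ and sum over the patterns. The measure in the statement is at most
\[
C^p\big(C(2pN)^2\delta^k\big)^{q_j}.
\]
Now $\ell_j$ is of order $\sqrt j$, so $\log N=o(\ell_j)$ and $\ell_j=o(N)$ as $j\to\infty$. The bound is therefore $\lambda^{-(1-\epsilon-o(1))kpN/2}$, which is at most $\theta_1^{pN}$ for large $j$.
\end{proof}

\subsection{Moments}
Let $\sigma=\psi_*(\varrho\,\dd t)$, where $\psi$ has size at most $L$ and $\varrho$ is any measurable function with $|\varrho|\le\mathbf 1_{\bD_1}$. For $\nu_1,\dots,\nu_n\in\bR$ and $\xi_0,\dots,\xi_n\in\bZ^D$, put
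\begin{equation}\label{eq:I}
I=\langle S_{j,\nu_n}e_{\xi_{n-1}}\cdots S_{j,\nu_1}e_{\xi_0}\sigma,\ e_{\xi_n}\rangle .
\end{equation}
All these data are independent of $\omega$.

\begin{lem}\label{lem:mom}
Given $L$ and an even integer $p$, for all large $j$ and $j\le N=mn\le j^3$ we have
\[
\bE|I|^p\le(3^n\theta_1^N)^p .
\]
The threshold for $j$ does not depend on $\psi$, $\varrho$, the $\nu_i$ or the $\xi_i$.
\end{lem}

\begin{proof}
The idea is to use the orbit itself as the integration variable. For $0<s\le2^{-j}$ let
\[
\Gamma_i=\gamma_s-\gamma_s*\gamma_{2^{-j}}\ \text{ if }i\equiv m-1\!\!\pmod m,\qquad\Gamma_i=\gamma_s\ \text{ otherwise}.
\]
By the definition of $S_{j,\nu}$, the number $I$ is the bounded limit as $s\to0$ of
\[
I_s=\int\varrho(t)\,\Psi(t,z)\prod_{i=0}^{N-1}\Gamma_i\big(z_{i+1}-G(x_i)\big)\,\dd t\,\dd z_1\cdots\dd z_N .
\]
Here $z_i\in\fp^{-1}(U)\subset\bR^{D+1}$, $x_0=\psi(t)$ and $x_i=\fp(z_i)$. The factor $\Psi$ is the product of the $e_{\xi_l}(x_{lm})$ and of the phases $e^{i\nu_l(z_i)_{D+1}}$, for $(l-1)m<i\le lm$. It has modulus one and does not depend on $\omega$.

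Multiplying $p/2$ copies of $I_s$ and $p/2$ copies of $\overline{I_s}$, we get
\[
\bE|I_s|^p\le\int\Big|\bE\prod_{y}\Gamma_y\big(z_y^+-G(x_y)\big)\Big|\,\dd\mathbf t\,\dd\mathbf z .
\]
The product is over the positions $y=(\alpha,i)$, with $\Gamma_y=\Gamma_i$, $x_y=x^\alpha_i$ and $z_y^+=z^\alpha_{i+1}$, and $\mathbf t$ ranges over $\bD_1^p$. The set $J$ of isolated marked positions is a function of $(\mathbf t,\mathbf z)$ alone. We split the integral according to $J$.

\emph{Case $\sharp J<\epsilon pn$.} Move the absolute value inside the expectation and exchange the order of integration. For fixed $\omega$, change variables to $\zeta_y=z_y^+-G(x_y)$. This change is triangular with Jacobian one, and $|\zeta_y|\le2^{1-j}$ on the support of the integrand. Since $\prod_y\|\Gamma_y\|_{L^1}\le2^{pn}$, Lemma~\ref{lem:rec} bounds this part by $2^{pn}\theta_1^{pN}$.

\emph{Case $\sharp J\ge\epsilon pn$.} Fix $(\mathbf t,\mathbf z)$. For $y\in J$ choose $c(y)\in\cN_j$ within $\delta$ of $x_y$. The corresponding bump function in \eqref{eq:X} equals $1$ at $x_y$. Because $y$ is isolated, it vanishes at the points of all other positions. Thus $\omega_{j,c(y)}$ appears only in the factor indexed by $y$, and it appears there as an additive term in $G(x_y)$. Averaging over the independent variables $\omega_{j,c(y)}$, $y\in J$, replaces each of these $\Gamma_y$ by $\Gamma_y*\gamma_a$.

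The function $\Gamma_y*\gamma_a=\gamma_s*(\gamma_a-\gamma_{2^{-j}}*\gamma_a)$ is supported in the ball of radius $2a$ and is bounded by $C2^{-j}a^{-D-2}$. Let $\Gamma_*$ be the uniform probability density on the ball of radius $3a$. Then $\Gamma_**\gamma_a$ is a fixed multiple of $a^{-D-1}$ on the ball of radius $2a$, so
\[
|\Gamma_y*\gamma_a|\le C2^{-j/2}\,\Gamma_**\gamma_a .
\]
Undoing the averaging on the right side, we obtain
\[
\Big|\bE\prod_y\Gamma_y\big(z_y^+-G(x_y)\big)\Big|\le(C2^{-j/2})^{\sharp J}\,\bE\prod_{y\in J}\Gamma_*\big(z_y^+-G(x_y)\big)\prod_{y\notin J}\big|\Gamma_y\big(z_y^+-G(x_y)\big)\big| .
\]
Now fix $J$ and integrate the right side over all $(\mathbf t,\mathbf z)$, dropping the isolation constraint. For each $\omega$, integrating each orbit from its last variable to its first shows that the product has integral at most $2^{pn}|\bD_1|^p$. There are at most $2^{pn}$ sets $J$. This part is therefore at most $4^{pn}|\bD_1|^p(C2^{-j/2})^{\epsilon pn}$, which is less than $\theta_1^{pN}$ for large $j$, since $m$ is fixed.

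Adding the two parts and letting $s\to0$ proves the lemma.
\end{proof}

\subsection{A uniform estimate for finite times}
Let $\mathcal D_L$ be the set of standard measures $\psi_*(\varrho\,\dd t)$ with $\psi$ of size at most $L$ and $\|\varrho\|_{\cC^K}\le1$, where this norm dominates the supremum. Let $C_0=2/\theta_4$, and define the seminorm
\[
[u]=\sup\ C_0^{-j}\,\theta_4^{-m|W|}\,\|Wu\|_w .
\]
The supremum is over $j\ge j_1$, $|\nu|\le4^j$ and all $(j,\nu)$-words $W$ with $m|W|\le j^3$.

\begin{lem}\label{lem:finite}
There is $K$ such that, almost surely, $\sup_{\sigma\in\mathcal D_L}[\sigma]<\infty$ for every $L$.
\end{lem}

\begin{proof}
Fix an integer $L$. A word of length $n$ multiplies total variation by at most $2^n$. This takes care of the words with $mn<j$, by the choice of $C_0$, and of any finite set of values of $j$. So let $j$ be large and $j\le N=mn\le j^3$.

Consider \eqref{eq:I} with $\nu_i\in\{0,\nu\}$ and $|\nu|\le4^j$, and put $\mathsf w=\prod_{i=0}^n\langle\xi_i\rangle$. We can write $I=\int H(x,\nu)\,\dd\sigma(x)$, where $|H|\le2^n$. By the chain rule and $|\nu|\le4^N$, the function $H$ is $\Lambda^N\mathsf w$-Lipschitz in $(x,\nu)$, for a constant $\Lambda\ge2$ that does not depend on $K$ or $L$. Fix $K\ge2$ with
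\[
\kappa^{-K/k}\Lambda\le\theta_1 .
\]

Cut $\bD_1$ by a grid of mesh $h=\kappa^{-N/k}$ into at most $C\kappa^N$ pieces. On each piece, a pair $(\psi,\varrho)$ from $\mathcal D_L$ is within $C_Lh^K$ of its Taylor polynomial of degree $K-1$. So the restrictions of these pairs to the piece admit a $C_Lh^K$-net for the supremum norm, which consists of such restrictions and has cardinality at most $C_Lh^{-C_K}$. Take also an $h^K$-net in $\{|\nu|\le4^j\}$. Passing to the nets changes the contribution of a piece to $I$ by at most $C_Lh^K\Lambda^N\mathsf w\le C_L\theta_1^N\mathsf w$.

There are at most $C_Le^{C_1N}$ ways to choose a piece, a point of each net, and the set of $i$ with $\nu_i=\nu$. For each choice and each $(\xi_0,\dots,\xi_n)$, Lemma~\ref{lem:mom} and Markov's inequality give
\[
\bP\big(|I|>3^n\theta_2^N\mathsf w\big)\le\kappa^{-pN}\mathsf w^{-p}.
\]
Choose an even $p$ with $\sum_\xi\langle\xi\rangle^{-p}\le2$ and $\kappa^p\ge4e^{C_1+1}$. The union of all these events has probability at most $C_Le^{-N}$, and $\sum_j\sum_{N\ge j}e^{-N}<\infty$. By the Borel--Cantelli lemma, almost surely none of them occurs for large $j$.

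Summing over the pieces, we get $|I|\le C_L3^n\theta_3^N\mathsf w$ for all $\sigma\in\mathcal D_L$, all $|\nu|\le4^j$ and all $\xi_i$. Finally, expand the multipliers of a word and the test function by \eqref{eq:fourier}. This gives
\[
\|W\sigma\|_w\le C_LC_*(3C_*)^n\theta_3^N\le C_LC_*\theta_4^N ,
\]
by the choice of $m$.
\end{proof}

Every standard measure is a multiple of an element of some $\mathcal D_L$. Using a partition of unity and local foliations by unstable discs, a smooth density $v$ supported in a given compact subset of $U$ is an integral of elements of a fixed $\mathcal D_L$, with total weight at most $C\|v\|_{\cC^K}$. Hence, almost surely, $[u]<\infty$ for all standard measures and smooth densities, and
\begin{equation}\label{eq:smooth}
[v]\le C\|v\|_{\cC^K}\qquad\text{if }\operatorname{supp}v\subset U_0 .
\end{equation}

\subsection{From finite times to all times}\label{sub:all}
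From now on $\omega$ is fixed and constants may depend on it. Proposition~\ref{prop:key} follows from \eqref{eq:smooth} and the next lemma.

\begin{lem}\label{lem:all}
There is $j_0$ such that $\|u\|_{j,\nu}\le C_0^j[u]$ for all $u$, all $j\ge j_0$ and all $|\nu|\le4^j$.
\end{lem}

\begin{proof}
For a constant $\beta$ to be chosen, put $\vartheta_j=\theta_4\exp(\beta\sum_{i\ge j}i^{-2})$. Fix $\bar n$. We show by downward induction on $j$ that
\begin{equation}\label{eq:ind}
\|Wu\|_w\le C_0^j\,\vartheta_j^{m|W|}[u]
\end{equation}
for all $u$, all $|\nu|\le4^j$ and all $(j,\nu)$-words with $|W|\le\bar n$. Throughout, $j\ge j_1$ and $j^3\ge m$. Let $n_j=\lfloor j^3/m\rfloor$. For $|W|\le n_j$, the inequality holds by the definition of $[u]$. In particular it holds for all large $j$.

Assume \eqref{eq:ind} for $j+1$, and let $W$ be a $(j,\nu)$-word of length $n>n_j$. For $\nu'\in\{0,\nu\}$ write
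\[
S_{j,\nu'}=S_{j+1,\nu'}+\Delta_{\nu'},\qquad\Delta_{\nu'}=R_{j+1,\nu'}-R_{j,\nu'} .
\]
By \eqref{eq:R} and \eqref{eq:smooth},
\begin{equation}\label{eq:Delta}
[\Delta_{\nu'}\varphi v]\le C^j\|v\|_w\qquad(\|\varphi\|_{\cC^r}\le1).
\end{equation}

Cut $W$ into at most $2n/n_j$ blocks of length at most $n_j$. Expand each block, and group the terms according to the places of the first and the last $\Delta$. The block becomes a sum of at most $n_j^2+1$ operators. One of them is a $(j+1,\nu)$-word. The others have the form $W''ZW'$, where $W'$ and $W''$ are $(j+1,\nu)$-words and
\[
Z=\Delta_{\nu'}\varphi\qquad\text{or}\qquad Z=\Delta_{\nu''}\varphi'\,\widetilde W\,\Delta_{\nu'}\varphi ,
\]
with $\widetilde W$ a $(j,\nu)$-word of length at most $n_j$. Let $|Z|$ be $1$ in the first case and $|\widetilde W|+2$ in the second. The definition of $[\,\cdot\,]$ applies to $\widetilde W$, and together with \eqref{eq:Delta} it gives
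\begin{equation}\label{eq:Z}
[Zv]\le C^j\theta_4^{m|Z|}\|v\|_w .
\end{equation}

Multiply out the blocks and merge adjacent $(j+1,\nu)$-words. Then $W$ is a sum of at most $(n_j^2+1)^{2n/n_j}$ terms
\[
W_sZ_sW_{s-1}\cdots Z_1W_0,\qquad s\le2n/n_j ,
\]
where the $W_i$ are $(j+1,\nu)$-words and the lengths add up to $n$. Applying alternately the induction hypothesis and \eqref{eq:Z}, we find
\[
\|Wu\|_w\le C_0^{j}\,C_2^{jn/n_j}\,\vartheta_{j+1}^{mn}[u],
\]
where $C_2\ge1$ does not depend on $j$, $\bar n$ or $\beta$. Since $jn/n_j\le2mn/j^2$, this proves \eqref{eq:ind} with $\beta=2\log C_2$.

Now choose $j_0$ so large that $\vartheta_{j_0}\le\theta_5$, and let $\bar n\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec:A}
We use Proposition~\ref{prop:erg}. Until further notice, basins refer to $F^q$. For $\varphi,\varphi'\in\cC^r$,
\[
\int\varphi\cdot\varphi'\circ F^{qn}\,\dd\eta_l=\langle\cL^{qn}(\varphi\eta_l),\varphi'\rangle=\eta_l(\varphi)\eta_l(\varphi')+O\big(\vartheta^n\|\varphi\|_{\cC^r}\|\varphi'\|_{\cC^r}\big).
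\]
Mollifying at a suitable exponentially small scale gives exponential mixing for H\"older observables.

Let $\sigma$ be a standard measure or a smooth density, nonnegative and of mass one. Write $\Pi\sigma=\sum_lc_l\eta_l$. Since multiplication by a real $\varphi\in\cC^r$ is bounded on $\cB_0$,
\[
\int\varphi\circ F^{qi}\,\varphi\circ F^{q(i+i')}\,\dd\sigma=\langle\cL^{qi'}(\varphi\,\cL^{qi}\sigma),\varphi\rangle=\sum_lc_l\,\eta_l(\varphi)^2+O(\vartheta^i+\vartheta^{i'}).
\]
Put $A_n=\frac1n\sum_{i<n}\varphi\circ F^{qi}$. For $n\le n'$ it follows that
\begin{equation}\label{eq:AA}
\int A_nA_{n'}\,\dd\sigma=\sum_lc_l\,\eta_l(\varphi)^2+O(1/n).
\end{equation}
Hence $\|A_n-A_{n'}\|^2_{L^2(\sigma)}=O(1/n)$. So $A_n$ converges $\sigma$-almost everywhere along the squares, and then along all integers because $\varphi$ is bounded. Using a countable dense set of functions $\varphi$, we see that the empirical measures of $\sigma$-almost every $x$ converge to an $F^q$-invariant probability $\eta^x$. Moreover
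\[
\int\eta^x\,\dd\sigma(x)=\Pi\sigma=\sum_lc_l\eta_l .
\]
Therefore, for almost every $x$, the measure $\eta^x$ is carried by $\bigcup_l\Bas(\eta_l)$. Being invariant, it is a convex combination $\sum_l\beta_l(x)\eta_l$, and $\int\beta_l\,\dd\sigma=c_l$. By \eqref{eq:AA},
\[
\int\Big(\sum_l\beta_l\,\eta_l(\varphi)\Big)^2\dd\sigma=\int\sum_l\beta_l\,\eta_l(\varphi)^2\,\dd\sigma .
\]
Take $\varphi$ for which the numbers $\eta_l(\varphi)$ are distinct. Strict convexity then forces $\eta^x\in\{\eta_1,\dots,\eta_{\ell'}\}$ almost everywhere.

Thus the basins of the $\eta_l$ cover almost every point of $U$ and, after reparametrizing, of every unstable disc. Also $c_l=\sigma(\Bas(\eta_l))$, which proves (c) by linearity. Since $\bar\mu$ is an average of iterates of $\Pi v_*$ under $\cL^m$, the measure $\bar\mu$ equals $\Pi\bar v$ for the average $\bar v$ of $T_0^iv_*$, $0\le i<q/m$. We will use this in a moment to see that every basin has positive volume.

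First we check that $F$ permutes the $\eta_l$. The second identity in \eqref{eq:renewal} can be applied with $\cL^q$ in mind as follows: $\Pi T_0^{qn}=\Pi$ and $S_{j_0,0}^n\to0$, so the range of $\Pi$ is spanned by the measures $\Pi T_0^iv$, with $v$ a smooth density and $i\ge0$. Each $T_0^iv$ is an integral of standard measures, of bounded size for fixed $i$. Hence every $\Bas(\eta_l)$ meets some unstable disc $\psi$ in a set of positive measure. The corresponding points of the disc $F\circ\psi$ have empirical measure $F_*\eta_l$. So $F_*\eta_l$ is one of $\eta_1,\dots,\eta_{\ell'}$, and $F_*$ is a permutation because $F_*^q\eta_l=\eta_l$.

Let $\mu_1,\dots,\mu_\ell$ be the averages over the cycles of this permutation. They are ergodic for $F$, and the $F$-basin of $\mu_i$ contains the basins of the $\eta_l$ in its cycle. The measure $\bar\mu=\Pi\bar v$ charges every $\eta_l$. Since $\Pi T_0^iv_*=T_0^i\Pi v_*$, the measure $\Pi v_*$ charges at least one $\eta_l$ in each cycle. The basin of that $\eta_l$ has positive volume, so each $\mu_i$ is physical. There are no other physical measures, as the basins of the $\mu_i$ cover almost all of $U$. This proves (a) and (b).

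For (d), recall that a Gibbs $u$-state is an invariant probability whose conditional measures on strong unstable leaves are absolutely continuous. For a $\cC^\infty$ diffeomorphism these leaves are $\cC^\infty$ and tangent to the cones. By (a), a Gibbs $u$-state gives full mass to $\bigcup_i\Bas(\mu_i)$. It is therefore a convex combination of the $\mu_i$. \qed

\section{Proof of Theorem~\ref{thmB}}\label{sec:B}
A mixing physical measure $\mu$ is ergodic for $F^q$, so it is one of the $\eta_l$ and belongs to $\cB$. Let $\cB_\mu$ be the closure in $\cB$ of the set of elements of $\cB$ that have a bounded density with respect to $\mu$. This space is invariant under $\cL$ and under multiplication by $\cC^r$ functions. For $u$ with bounded density, mixing gives $\cL^nu\to\langle u,1\rangle\mu$ weakly. Together with Theorem~\ref{thm:main}(a), this shows that $\cL$ has a spectral gap on $\cB_\mu$, with $1$ as a simple eigenvalue.

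For real $\varphi\in\cC^r$, the family $\nu\mapsto\cL(e^{i\nu\varphi}\,\cdot\,)$ is analytic on $\cB_\mu$. The Nagaev--Guivarc'h method \cite{HH} now gives (a). For $\varphi=\tau$ it gives $\nu_1>0$, $\vartheta<1$ and analytic functions $\Lambda$ and $\alpha$ such that
\begin{equation}\label{eq:char}
\int e^{i\nu\tau_n}\,\dd\mu=\Lambda(\nu)^n\alpha(\nu)+O(|\nu|\vartheta^n)\qquad(|\nu|\le\nu_1),
\end{equation}
where $\alpha(0)=1$ and $\log\Lambda(\nu)=i\mu(\tau)\nu-\frac12\varsigma^2\nu^2+O(\nu^3)$.

If $\varsigma=0$, the sums $\tau_n-n\mu(\tau)$ are bounded in $L^2(\mu)$, since correlations decay exponentially. Then $\tau-\mu(\tau)=\phi\circ F-\phi$ for some real $\phi\in L^2(\mu)$, and
\[
\Big|\int e^{i\nu\phi}e^{i\nu\tau_n}e^{-i\nu\phi\circ F^n}\,\dd\mu\Big|=1\qquad\text{for all }\nu\text{ and }n .
\]
This contradicts \eqref{eq:L2}, because $\mu$ has a bounded density with respect to $\bar\mu$. So $\varsigma>0$.

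The expansion in (b) now follows by the classical argument; see \cite[Chapter XVI]{Fe}, \cite{FL} and \cite[Section 5]{CF}. Apply Esseen's smoothing inequality with frequencies $|\nu|\le n^J$. After decreasing $\nu_1$, the Taylor expansion of \eqref{eq:char} on $|\nu|\le\nu_1$ produces the polynomials $P_i$, with an error $o(n^{-J/2})$. By Lemma~\ref{lem:mid}, the range $\nu_1\le|\nu|\le n^J$ contributes $O(n^{JA}\vartheta^n)$. The truncation error is $O(n^{-J-1/2})$.

For (c), let $\varphi,\varphi'\in\cC^\infty(M\times\bT)$, and let $\varphi_l,\varphi'_l$ be their Fourier coefficients in the second variable. Then
\[
\int\varphi\cdot\varphi'\circ\tilde F^n\,\dd\mu\,\dd z=\sum_{l\in\bZ}\int\varphi_{-l}\,e^{2\pi il\tau_n}\,\varphi'_l\circ F^n\,\dd\mu .
\]
By the spectral gap, the term $l=0$ converges exponentially fast to the product of the integrals. By Lemma~\ref{lem:mid}, the other terms add up to at most
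\[
C\vartheta^n\sum_{l\ne0}|l|^A\|\varphi_{-l}\|_{\cC^r}\|\varphi'_l\|_{\cC^r}\le C\vartheta^n\|\varphi\|_{\cC^{r'}}\|\varphi'\|_{\cC^{r'}},\qquad r'=r+\lceil A\rceil+2 .
\]
The case of H\"older observables follows by mollification. \qed

\appendix
\section{Useful estimates for unstable discs}\label{app}
The following estimates are standard for diffeomorphisms; see for instance \cite{ABV}. We include the proof because we use them for compositions of different maps, which may have critical points.

Let $\psi$ be an unstable disc of size at most $L$, and let $|\zeta_i|\le\zeta_0$. Put $\psi_s=F_{\zeta_{s-1}}\circ\dots\circ F_{\zeta_0}\circ\psi$, where in this formula $\zeta_0,\zeta_1,\dots$ denotes the given sequence of vectors. Let $d_s$ be the distance on $\bD_2$ defined by pulling back the Riemannian metric with $\psi_s$, and let $B_s(t,\rho)$ be its open balls.

\begin{lem}\label{lem:geom}
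There are $r_0,C>0$, depending on $L$ but not on $\omega$, $\psi$, $s$ or the sequence, such that for $t\in\bD_1$:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $d_{s+1}\ge\lambda d_s$;
\item $\dist(\psi_s(t),\psi_s(t'))\ge\lambda^{-1/2}d_s(t,t')$ whenever $d_s(t,t')\le r_0$;
\item $|B_s(t,\rho)|\le C\rho^k|B_s(t,r_0/2)|$ for $0<\rho\le r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \textbf{(A1)} and \textbf{(A2)}. It also shows that, for small $r_0$, the balls $B_s(t,2r_0)$ stay away from the boundary of $\bD_2$.

Let $\mathrm{II}_s$ be the second fundamental form of $\psi_s$, and let $H$ be the composition of the next $n_0$ maps. For tangent vectors $v$ and $v'$, the vector $\mathrm{II}_{s+n_0}(DHv,DHv')$ is the normal component of
\[
\nabla DH(v,v')+DH\,\mathrm{II}_s(v,v').
\]
Let $e\ge\lambda^{n_0}$ be the minimal expansion of $DH$ on the tangent plane. By \textbf{(A3)},
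\[
\|\mathrm{II}_{s+n_0}\|\le e^{-2}(C+e\|\mathrm{II}_s\|)\le C+\lambda^{-n_0}\|\mathrm{II}_s\| .
\]
The same formula for single steps now shows that $\mathrm{II}_s$ is bounded uniformly in $s$. So, for small $r_0$, the restriction of $\psi_s$ to $B_s(t,2r_0)$ parametrizes a graph of small slope over its tangent plane in normal coordinates. This gives (b). It also shows that $B_s(t,\rho)$ has Riemannian volume comparable to $\rho^k$ for $\rho\le r_0$.

Finally, the bound on $\mathrm{II}_i$ makes the logarithm of the Jacobian of the $i$-th map along $\psi_i$ uniformly Lipschitz for $d_i$. Since $d_i\le\lambda^{i-s}d_s$ for $i\le s$, the Jacobian of $\psi_s$ varies by a bounded factor on $B_s(t,r_0)$. This proves (c).
\end{proof}

\end{document}
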